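\documentclass[12pt,oneside]{amsart}
\usepackage{typearea}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ent}{\operatorname{Ent}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\mh}{\mathrm{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ssm}{\smallsetminus}
\renewcommand{\subset}{\subseteq}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[The Minimal House in Prime Degree]{Algebraic Integers of Small House and the Minimal House in Prime Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

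\begin{abstract}
We determine the smallest house of an algebraic integer of degree $p$ for every sufficiently large prime $p$. It equals $2^{1/p}$ if $p\equiv 1 \pmod 6$, and it is the positive root of $X^{p+2}-X^2-1$ if $p\equiv 5\pmod 6$. This disproves Boyd's conjecture that an algebraic integer of minimal house has asymptotically two thirds of its conjugates outside the unit circle. More generally, we classify the primitive non-reciprocal algebraic integers of degree $d$ and house less than $2^{1/d}$, up to finitely many exceptions. The main step is a sharp Schinzel--Zassenhaus theorem for polynomials in several variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha$ be a non-zero algebraic integer of degree $d$, with conjugates $\alpha_1,\ldots,\alpha_d\in\IC$ and minimal polynomial $P$. Its \textit{house} is $\max_i|\alpha_i|$ and its \textit{normalized house} is
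\[
H(\alpha)=\max_i|\alpha_i|^d.
\]
We write $\mh(d)$ for the smallest house of a non-zero algebraic integer of degree $d$ that is not a root of unity. A number attaining this minimum is called \textit{extremal}. The polynomial $X^d-2$ shows that $\mh(d)\le 2^{1/d}$.

We call $\alpha$ \textit{reciprocal} if $P^*=X^dP(1/X)$ equals $\pm P$. Roots of unity are reciprocal, and a reciprocal $\alpha\ne\pm1$ has even degree. We call $\alpha$ \textit{primitive} if $P$ is not a polynomial in $X^k$ for any $k\ge2$. If $k$ is maximal with $P\in\IZ[X^k]$, then $\alpha^k$ is primitive, $H(\alpha^k)=H(\alpha)$, and $\alpha^k$ is reciprocal if and only if $\alpha$ is. So it is enough to study $H$ on primitive numbers.

For $d\ge 3$ we define
\[
T_d=\frac{X^{d+2}+X+1}{X^2+X+1}\ \text{ if }d\equiv0\ (\mathrm{mod}\ 3),
\qquad
T_d=\frac{X^{d+2}+X^2+1}{X^2+X+1}\ \text{ if }d\equiv5\ (\mathrm{mod}\ 6).
\]
These are polynomials in $\IZ[X]$. We leave $T_d$ undefined for all other $d$.

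\begin{thm}\label{thm:main}
\begin{enumerate}
\item[(i)] A root $\alpha$ of $T_d$ is primitive, non-reciprocal, and of degree $d$. It satisfies $H(\alpha)<2$, and $H(\alpha)\to2$ as $d\to\infty$.
\item[(ii)] For all but finitely many primitive non-reciprocal algebraic integers $\alpha$ with $H(\alpha)<2$, one of $\alpha$ and $-\alpha$ is a root of some $T_d$.
\end{enumerate}
\end{thm}

Schinzel and Zassenhaus~\cite{SZ} asked whether $\mh(d)^d$ is bounded away from $1$, and Dimitrov~\cite{Dimitrov} proved $\mh(d)^d\ge2^{1/4}$. Pritsker~\cite{Pritsker} improved the constant for a class of reciprocal numbers. Lower bounds in the non-reciprocal case go back to Cassels~\cite{Cassels} and Smyth~\cite{Smyth}. Dubickas~\cite{Dubickas} showed that $H(\alpha)>1.36$ for non-reciprocal $\alpha$ of large degree.

Exact values of $\mh(d)$ were computed by Boyd~\cite{Boyd} for $d\le12$ and by Rhin and Wu~\cite{RhinWu} for $d\le 28$. Theorem~\ref{thm:main} gives the exact value for all large prime degrees.

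\begin{cor}\label{cor:prime}
Let $p$ be a sufficiently large prime number.
\begin{enumerate}
\item[(i)] If $p\equiv1\pmod 6$, then $\mh(p)=2^{1/p}$. The extremal numbers of degree $p$ are the roots of $X^p\pm2$.
\item[(ii)] If $p\equiv5\pmod 6$, then $\mh(p)$ is the positive root of $X^{p+2}-X^2-1$. The extremal numbers of degree $p$ are the roots of $T_p(\pm X)$.
\end{enumerate}
\end{cor}

The value in (ii) agrees with the computations for $p=17$ and $p=23$, see Wu~\cite{Wu}.

Let $\nu(\alpha)$ denote the number of conjugates of $\alpha$ of modulus greater than $1$. Boyd's Conjecture (C) in~\cite{Boyd} states that $\nu(\alpha)/d\to2/3$ as $d\to\infty$ for extremal $\alpha$ of degree $d$; see also~\cite{Stankov}. The numbers in Corollary~\ref{cor:prime}(i) have $\nu(\alpha)=d$, and there are infinitely many primes $p\equiv1\pmod6$. So the conjecture fails.

\begin{cor}\label{cor:boyd}
For infinitely many $d$, every extremal $\alpha$ of degree $d$ satisfies $\nu(\alpha)=d$.
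\end{cor}

We can also locate all limit points of the normalized house on non-reciprocal numbers.

\begin{cor}\label{cor:limit}
The set of limit points of $\{H(\alpha):\alpha\text{ non-reciprocal}\}$ is $[2,\infty)$.
\end{cor}

There do exist exceptions in Theorem~\ref{thm:main}(ii). For example, the roots of $X^4+X+1$ have normalized house $1.96\ldots$. Our proof is by contradiction and gives no bound for the exceptions, nor for the threshold in Corollary~\ref{cor:prime}. It does not treat reciprocal numbers, so it does not determine $\mh(d)$ for even $d$.

The constant $2$ comes from the following result on polynomials in several variables, in which reciprocal polynomials are allowed. It is a quantitative counterpart of Kronecker's Theorem in several variables, for which we refer to Boyd~\cite{BoydKronecker}.

\begin{thm}\label{thm:several}
Let $F\in\IZ[X_1,\ldots,X_r]$ be irreducible of total degree $d$ with $F(0)=1$. Suppose that $F$ is not a polynomial in a single monomial. Then $F$ has a zero $x\in\IC^r$ with $\max_i|x_i|\le2^{-1/d}$.
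\end{thm}

The polynomial $1-X_1^d-X_2^d$ shows that this is best possible for every $d$.

The proof of Theorem~\ref{thm:main} has three steps. In Section~\ref{sec:short} we consider the power series $P/P^*$, which has integral coefficients. As in Smyth's work~\cite{Smyth}, we write it as a quotient of two Blaschke products. Salem~\cite{Salem} and Cantor~\cite{Cantor} gave rationality criteria for integral power series of this kind. We prove a uniform criterion which bounds the length of a numerator and of a denominator, though not their degrees. Its proof is a form of the pigeonhole argument that is classical in the theory of Pisot numbers. Multiples of bounded length were recently obtained by Rubin~\cite{Rubin} for certain families of Salem numbers, using Hankel determinants.

An infinite family of such $P$ therefore comes from specializing a single Laurent polynomial $F$ in several variables. The bound on the house makes $F$ zero-free on a large domain. In Section~\ref{sec:zerofree} we show that this determines $F$ almost completely. The central idea is to follow the zeros of $F$ that issue from an edge of its Newton polytope. Their displacement is governed by non-zero algebraic integers, so it cannot be small for all of them. This forces certain edges to be long, and convex geometry leaves only two cases. A Schur--Cohn transformation shows that $F$ is a trinomial in the case that matters for units.

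In Section~\ref{sec:proofs} we pass between one and several variables by means of theorems of Bombieri--Masser--Zannier and of Lawton. The results above then follow from an estimate for the roots of trinomials.

\section{Constructing Short Multiples}\label{sec:short}

The \textit{length} of a polynomial is the sum of the absolute values of its coefficients. We write $\ent$ for the Shannon entropy, taken with the natural logarithm.

\begin{lemma}\label{lem:entropy}
Let $Z$ be a random variable with finitely many values, all of them integers, and let $\mu=\IE|Z|$. Then $\ent(Z)\le1+\log(1+2\mu)$ and $\ent(Z)\le3\sqrt\mu$.
\end{lemma}
\begin{proof}
We may assume $\mu>0$. For $t>0$, Gibbs' Inequality gives
\[
\ent(Z)\le t\mu+\log\sum_{n\in\IZ}e^{-t|n|}\le t\mu+\log(1+2/t).
\]
Take $t=1/\mu$ for the first bound and $t=1/\sqrt\mu$ for the second.
\end{proof}

\begin{lemma}\label{lem:folner}
For every $m\ge1$ there is $C(m)$ with the following property. If $A$ is a non-empty set of at most $m$ non-negative integers, then there is a non-empty set $S$ of at most $C(m)$ non-negative integers with $\#(S+A)\le\frac32\#S$.
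\end{lemma}
\begin{proof}
The $j$-fold sumset $A+\cdots+A$ has at most $(j+1)^m$ elements. So its cardinality grows by a factor of at most $3/2$ at some step $j$ that is bounded in terms of $m$. We take $S$ to be this sumset.
\end{proof}

\begin{prop}\label{prop:short}
There is an absolute constant $L$ with the following property. Let $f=\sum f_kz^k$ and $g=\sum g_kz^k$ lie in $\IR[[z]]$ and satisfy
\[
\sum f_k^2\le1,\qquad \sum g_k^2\le1,\qquad |g_0|\ge\frac12,\qquad f/g\in\IZ[[z]].
\]
Then $f/g=b/a$ with $a,b\in\IZ[z]$ of length at most $L$.
\end{prop}
\begin{proof}
We fix an integer $B\ge1$ with $2\log(2B+1)>\frac32\log(70B)+1$ and set $\epsilon=1/(333B^2)$. We also fix absolute constants $1/5=\theta_0>\theta_1>\cdots>0$ with
\begin{equation}\label{eq:theta}
3B\,C(2/\theta_i)\sqrt{\theta_{i+1}}<1/4\quad\text{for all }i.
\end{equation}
Let $w_k=f_k^2+g_k^2$ and $A_i=\{k:w_k>\theta_i\}$. Then $0\in A_i$ and $\#A_i\le2/\theta_i$. As $\sum w_k\le2$, there is $i\le2/\epsilon$ for which the sum of $w_k$ over $A_{i+1}\ssm A_i$ is at most $\epsilon$. Let $S$ be the set that Lemma~\ref{lem:folner} attaches to $A_i$.

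For $s\in S$ let $a_s$ and $b_s$ be independent and uniformly distributed on $\{-B,\ldots,B\}$. We set
\[
v_k=\sum_{\substack{s\in S\\ k-s\in A_{i+1}}}(a_sf_{k-s}-b_sg_{k-s})
\quad\text{and}\quad
\rho_k=\sum_{\substack{s\in S\\ k-s\in A_{i+1}}}w_{k-s}.
\]
All but finitely many of these sums are empty. We have $\IE v_k^2\le B^2\rho_k$ and $\IE v_k^4\le3B^4\rho_k^2$. Moreover, $\rho_k\le2$ for all $k$ and $\sum_{k\notin S+A_i}\rho_k\le\epsilon\#S$.

Let $Z_k=\lfloor4v_k+1/2\rfloor$. Then $|Z_k|\le8|v_k|$, and so $|Z_k|\le(8v_k)^4$ because $Z_k$ is an integer. Hence $\IE|Z_k|\le12B$ and $\IE|Z_k|\le(111B^2\rho_k)^2$. We apply the first bound in Lemma~\ref{lem:entropy} for $k\in S+A_i$ and the second one for all other $k$. This yields
\[
\sum_k\ent(Z_k)\le\tfrac32\#S\log(70B)+333B^2\epsilon\#S<2\#S\log(2B+1).
\]
The right-hand side is the entropy of $(a_s,b_s)_{s\in S}$. So two distinct values of this tuple lead to the same sequence $(Z_k)_k$.

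Their difference defines $a,b\in\IZ[z]$, not both zero, with exponents in $S$ and coefficients of modulus at most $2B$. Their lengths are bounded by an absolute constant. Consider a coefficient of $af-bg$. The $f_k$ and $g_k$ with $k\in A_{i+1}$ contribute at most $1/4$ in modulus. The others contribute at most $2B\#S\sqrt{2\theta_{i+1}}$, which is less than $1/4$ by (\ref{eq:theta}). Thus all coefficients of $af-bg=g\cdot(af/g-b)$ have modulus less than $|g_0|$. If $af/g-b\in\IZ[[z]]$ were non-zero, then the lowest non-zero coefficient of this product would be an integral multiple of $g_0$. Therefore $af=bg$, and this implies $a\neq0$.
\end{proof}

\begin{cor}\label{cor:short}
Let $P$ be the minimal polynomial of a non-reciprocal algebraic integer $\alpha$ with $H(\alpha)\le2$. Then $P/P^*=b/a$ with $a,b\in\IZ[z]$ of length at most $L$.
\end{cor}
\begin{proof}
The polynomials $P$ and $P^*$ are coprime, so $P$ has no root on the unit circle. We have $P/P^*\in\IZ[[z]]$ as $P^*(0)=1$. Set
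\[
g=\prod_{|\alpha_i|>1}\frac{1-\alpha_iz}{\alpha_i-z}\quad\text{and}\quad f=gP/P^*.
\]
Both functions have real coefficients, are holomorphic on the closed unit disk, and have modulus $1$ on its boundary. Moreover, $|g(0)|\ge1/H(\alpha)$. So Proposition~\ref{prop:short} applies by Parseval's Identity.
\end{proof}

\section{Zero-Free Domains}\label{sec:zerofree}

Let $F=\sum_\lambda a_\lambda X^\lambda$ be a non-zero Laurent polynomial in $X=(X_1,\ldots,X_r)$ with real coefficients. Its \textit{support} is $\supp F=\{\lambda\in\IZ^r:a_\lambda\ne0\}$, and its \textit{Newton polytope} is the convex hull of the support. We set $\overline F=F(X_1^{-1},\ldots,X_r^{-1})$. Let $\IT$ be the unit circle. For $w\in\IC^r$ and $x\in\IT^r$ we write $e^{-w}x=(e^{-w_1}x_1,\ldots,e^{-w_r}x_r)$. The \textit{Ronkin function} of $F$ is
\[
N_F(w)=\int_{\IT^r}\log|F(e^{-w}x)|\,dx\qquad(w\in\IR^r),
\]
where $dx$ is the Haar probability measure.

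We use three standard facts, see~\cite{PR}. First, $N_F$ is finite and convex. Second, if $N_F$ is affine on an open set $U$, then $F(e^{-w}x)\ne0$ for all $w\in U$ and $x\in\IT^r$. Third,
\begin{equation}\label{eq:vertex}
\log|a_\lambda|-\ip w\lambda\le N_F(w)\quad\text{for every vertex $\lambda$ of the Newton polytope.}
\end{equation}

\begin{prop}\label{prop:zerofree}
Let $r\ge2$ and let $F=\sum a_\lambda X^\lambda$ be irreducible in $\IZ[X_1^{\pm1},\ldots,X_r^{\pm1}]$. Suppose that its Newton polytope $\Delta$ has dimension $r$, that $0$ is a vertex of $\Delta$, and that $a_0=1$. Let $\omega\in\IR^r$ satisfy
\[
N_F(\omega)\le0\quad\text{and}\quad0\le\ip\omega\lambda\le\log2\ \text{ for all }\lambda\in\supp F.
\]
Then one of the following holds.
\begin{enumerate}
\item[(A)] There is exactly one $v\in\supp F$ with $\ip\omega v=\log2$, and $a_v=\pm2$.
\item[(B)] We have $F=1\pm X^\lambda\pm X^\mu$ with $\ip\omega\lambda=\ip\omega\mu=\log2$.
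\end{enumerate}
\end{prop}

Case (A) occurs for $F=1+X_1+X_2+2X_1X_2$. We need three preliminary lemmas. The first is a form of Visser's Inequality~\cite{Visser}.

\begin{lemma}\label{lem:visser}
Let $A=\sum c_\kappa X^\kappa$ be a Laurent polynomial with at least two terms. There are distinct $\lambda,\mu\in\supp A$ with $\max_{\IT^r}|A|^2\ge2|c_\lambda c_\mu|+\sum_\kappa|c_\kappa|^2$.
\end{lemma}
\begin{proof}
We restrict to a one-parameter subgroup that separates the exponents. So we may assume $A=c_0+\cdots+c_mz^m$ with $m\ge1$ and $c_0c_m\ne0$. For $\zeta\in\IT$, the mean of $|A|^2$ over the solutions of $z^m=\zeta$ is $\sum|c_k|^2+2\re(\overline{c_0}c_m\zeta)$. A suitable $\zeta$ gives the claim.
\end{proof}

The second lemma follows from the classical Schur--Cohn recursion.

\begin{lemma}\label{lem:schur}
If $z_1,\ldots,z_n$ lie in the open unit disk, then
\[
0<\prod_{i,j=1}^n(1-\overline{z_i}z_j)\le\bigl(1-|z_1\cdots z_n|^2\bigr)^n.
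\]
\end{lemma}
\begin{proof}
Let $A=\prod(1-\overline{z_i}z)$, $A^\#=\prod(z-z_i)$, and $\beta=A^\#(0)$. The double product is $D(A)=\prod_jA(z_j)$. It is positive since its off-diagonal factors come in conjugate pairs. The polynomial $A_1=(A-\overline\beta A^\#)/(1-|\beta|^2)$ has constant term $1$ and degree less than $n$. It has no zeros in the closed unit disk, as $|A^\#|\le|A|$ there. So $A_1=\prod_{k=1}^{n-1}(1-\overline{w_k}z)$ with $|w_k|<1$. Reflecting the definition of $A_1$ gives $(1-|\beta|^2)zA_1^\#=A^\#-\beta A$, where $A_1^\#=\prod(z-w_k)$. Hence $A=A_1+\overline\beta zA_1^\#$ and $A(w_k)=A_1(w_k)$. We find
\[
\frac{D(A)}{(1-|\beta|^2)^n}=\prod_jA_1(z_j)=\prod_k\overline{A(w_k)}=D(A_1).
\]
The right-hand side is at most $1$ by induction on $n$.
\end{proof}

The third lemma is the arithmetic core of the proof.

\begin{lemma}\label{lem:twovar}
Let $0<\rho<1$. Let $G\in\IZ[x,y]$ have degree $m$ in $x$, satisfy $G(0,y)=1$, and have no zeros with $|x|<\rho$ and $|y|\le1$. Suppose that $E=G(x,0)$ has degree $n\ge1$ and leading coefficient $\pm1$. Suppose also that $G(\xi,y)$ is a non-zero polynomial for each root $\xi$ of $E$. Then
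\[
\rho^m+\rho^{2n}\le1.
\]
If equality holds, then the coefficient of $x^m$ in $G(x,1)$ has modulus $\rho^{-m}$.
\end{lemma}
\begin{proof}
Let $\xi$ be a root of $E$, so $|\xi|\ge\rho$. If $|\xi|=\rho$, then $G(\xi,y)$ is a limit of polynomials without zeros in the unit disk. It vanishes at $y=0$ but not identically, which contradicts Hurwitz's Theorem. So $|\xi|>\rho$, and $\xi'=\rho^2/\overline\xi$ satisfies $|\xi'|<\rho$. For all $\gamma\in\IC$ we have
\[
\frac{|\xi|^2}{\rho^2}|\xi'-\gamma|^2-|\xi-\gamma|^2=\frac{(|\xi|^2-\rho^2)(|\gamma|^2-\rho^2)}{\rho^2}.
\]
We fix $y$ with $|y|\le1$ and apply this to the roots $\gamma$ of $G(x,y)$. It follows that the function $h(y)=G(\xi,y)/G(\xi',y)$, which is holomorphic on the closed unit disk, satisfies
\begin{equation}\label{eq:hbound}
|h(y)|\le(|\xi|/\rho)^m.
\end{equation}
Equality in (\ref{eq:hbound}) requires $G(x,y)$ to have $m$ roots, all of modulus $\rho$.

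Let $b(\xi)$ be the lowest non-zero coefficient of $G(\xi,y)$. The lowest non-zero Taylor coefficient of $h$ is $b(\xi)/E(\xi')$. Cauchy's Inequality gives
\begin{equation}\label{eq:cauchy}
|b(\xi)|\le(|\xi|/\rho)^m|E(\xi')|.
\end{equation}
Let $\xi_1,\ldots,\xi_n$ be the roots of $E$, listed with multiplicity. They are algebraic integers with $|\xi_1\cdots\xi_n|=1$. The map $\xi\mapsto b(\xi)$ commutes with Galois conjugation, so $b(\xi_1)\cdots b(\xi_n)$ is a non-zero rational integer. If $z_i=\rho/\xi_i$, then $E(\xi_i')=\prod_j(1-\overline{z_i}z_j)$. We multiply the inequalities (\ref{eq:cauchy}) and use Lemma~\ref{lem:schur} to get
\[
1\le\rho^{-mn}(1-\rho^{2n})^n.
\]
This is the first claim.

If equality holds here, then it holds in (\ref{eq:cauchy}). By Parseval's Identity, $h$ is then a constant multiple of a power of $y$, and (\ref{eq:hbound}) is an equality at $y=1$. The second claim follows as $G(0,1)=1$.
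\end{proof}

For the rest of this section, $F$, $\Delta$, and $\omega$ are as in Proposition~\ref{prop:zerofree}. Let $\sigma$ be the cone generated by $\Delta$ and set
\[
\Omega=\{w\in\IR^r:\ip w\lambda>0\text{ for all }\lambda\in\sigma\ssm\{0\}\}.
\]
This is a non-empty open convex cone, and $\omega+\Omega\subset\Omega$. A \textit{neighbor} is a vertex of $\Delta$ that is joined to $0$ by an edge. The neighbors generate the extreme rays of $\sigma$.

\begin{lemma}\label{lem:domain}
We have $F(e^{-w}x)\ne0$ for all $w\in\omega+\Omega$ and $x\in\IT^r$.
\end{lemma}
\begin{proof}
Let $w'\in\Omega$. The function $t\mapsto N_F(\omega+tw')$ is convex and tends to $\log|a_0|=0$ as $t\to\infty$. So it is non-increasing and non-negative. As $N_F(\omega)\le0$, it vanishes for $t\ge0$. Thus $N_F$ vanishes on the open set $\omega+\Omega$.
\end{proof}

\begin{lemma}\label{lem:edge}
\begin{enumerate}
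\item[(i)] Every neighbor $u$ satisfies $\ip\omega u\ge\frac12\log2$. In particular, $\omega\in\Omega$.
\item[(ii)] Suppose that $\omega$ is a positive multiple of an integral vector, that equality holds in (i) for some $u$, and that there is exactly one $v\in\supp F$ with $\ip\omega v=\log2$. Then $a_v=\pm2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u$ be a neighbor. Consider $q=\tau\eta$ with $\tau>0$ and $\eta\in\Omega\cap\IZ^r$, and suppose $q+\Omega\subset\omega+\Omega$. We choose $\eta'\in\IZ^r$ with $\ip{\eta'}u=0$ and $\ip{\eta'}\lambda>0$ for all $\lambda\in\supp F$ outside the edge $[0,u]$. We may arrange that $\ip{\eta'}\lambda\ne\ip{\eta'}\mu$ whenever $\lambda,\mu\in\supp F$ and $\lambda-\mu\notin\IR u$. Set
\[
G(x,y)=\sum_\lambda a_\lambda x^{\ip\eta\lambda}y^{\ip{\eta'}\lambda}\quad\text{and}\quad\rho=e^{-\tau}.
\]
Distinct terms of $F$ give distinct monomials in $G$, and $G(0,y)=1$. By Lemma~\ref{lem:domain}, $G$ has no zeros with $|x|<\rho$ and $0<|y|\le1$. By Hurwitz's Theorem the same holds for $y=0$. The polynomial $E=G(x,0)$ has degree $\ip\eta u$ and leading coefficient $a_u$. As its roots have modulus at least $\rho$, we get
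\begin{equation}\label{eq:au}
|a_u|\le e^{\ip qu}.
\end{equation}

Let $u_0$ be the primitive integral vector in the direction of $u$. The part of $F$ supported on a line parallel to $u$ is a monomial times a polynomial in $X^{u_0}$. Suppose $G(\xi,y)$ vanishes identically for a root $\xi$ of $E$. By the choice of $\eta'$, all these polynomials vanish at $\xi^{\ip\eta{u_0}}$. Then $F$ has a non-unit factor in $\IZ[X^{u_0}]$. This is impossible as $F$ is irreducible and $\dim\Delta\ge2$.

So Lemma~\ref{lem:twovar} applies if $a_u=\pm1$, and it yields
\begin{equation}\label{eq:edge}
\exp\Bigl(-\max_{\lambda\in\Delta}\ip q\lambda\Bigr)+\exp\bigl(-2\ip qu\bigr)\le1.
\end{equation}
Now let $q$ tend to $\omega$ through rational points of $\omega+\Omega$. Part (i) follows from (\ref{eq:edge}) if $a_u=\pm1$, and from (\ref{eq:au}) otherwise.

In (ii) we may take $q=\omega$. Then (\ref{eq:au}) gives $a_u=\pm1$, and (\ref{eq:edge}) is an equality. The last claim of Lemma~\ref{lem:twovar} gives $|a_v|=2$.
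\end{proof}

We define the \textit{level} of $\lambda\in\IR^r$ to be $\ip\omega\lambda/\log2$. Let $F_\ell$ be the sum of the terms of $F$ of level $\ell$. Then $F=\sum_{0\le\ell\le1}F_\ell$, and $F_0=1$ by Lemma~\ref{lem:edge}(i). Proposition~\ref{prop:zerofree} is the combination of the next two lemmas.

\begin{lemma}\label{lem:caseA}
If $F_1$ has at most one term, then (A) holds.
\end{lemma}
\begin{proof}
Let $\eta\in\Omega\cap\IZ^r$, and let $A$ be the sum of the terms of $F$ on which $\ip\eta\cdot$ is maximal. For $w\in\omega+\Omega$ and $x\in\IT^r$, the polynomial
\[
\sum_\lambda a_\lambda(e^{-w}x)^\lambda z^{\ip\eta\lambda}
\]
in $z$ has constant term $1$ and no zeros in the unit disk. Hence $|A(e^{-w}x)|\le1$, and by continuity this also holds for $w=\omega$. If $A$ had two or more terms, Lemma~\ref{lem:visser} would give distinct $\lambda,\mu\in\supp F$ with $e^{-\ip\omega\lambda}+e^{-\ip\omega\mu}\le1$. Both would have level $1$, contrary to the hypothesis.

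So $\ip\eta\cdot$ has a unique maximum on $\Delta$. The set of real vectors without this property is a finite union of rational polyhedral cones. It contains no rational point of $\Omega$, so it is disjoint from $\Omega$. As $\Omega$ is connected, one vertex $v$ of $\Delta$ is the unique maximum for all elements of $\Omega$. By duality,
\begin{equation}\label{eq:corner}
v-\Delta\subset\sigma.
\end{equation}

Let $K$ be the set of points of $\sigma$ of level $1$. It is a polytope of dimension $r-1\ge1$. Every neighbor has level at least $1/2$, so $\frac12K\subset\Delta$. If $v$ has level $\ell$, then (\ref{eq:corner}) gives $v-\frac12K\subset(\ell-\frac12)K$. We compare diameters and find $\ell=1$. So $\frac12K$ is symmetric about $v/2$.

Let $u$ be a neighbor and write $u=t\kappa$, where $t\ge1$ and $\kappa$ is a vertex of $\frac12K$. Then $v-\kappa$ is a vertex of $\frac12K$ other than $\kappa$. It lies on an extreme ray of $\sigma$ and is the sum of $v-u\in\sigma$ and $(t-1)\kappa\in\sigma$. This forces $t=1$. Thus all neighbors have level $1/2$. They span $\IR^r$, so $\omega/\log2$ is a rational vector. We conclude by Lemma~\ref{lem:edge}(ii).
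\end{proof}

\begin{lemma}\label{lem:caseB}
If $F_1$ has at least two terms, then (B) holds.
\end{lemma}
\begin{proof}
For $x\in\IT^r$ and $s\in\IC$ we set
\[
f(x,s)=F(e^{-(1+s)\omega}x)=\sum_\ell F_\ell(x)2^{-\ell(1+s)}
\quad\text{and}\quad
f^\#(x,s)=2^{-s}\,\overline{f(x,-\overline s)}.
\]
By Lemma~\ref{lem:domain}, $f$ does not vanish for $\re s>0$. It tends to $1$ uniformly as $\re s\to\infty$. We claim
\begin{equation}\label{eq:reflect}
|f^\#(x,s)|\le|f(x,s)|\quad\text{for }\re s\ge0.
\end{equation}
Indeed, let $\delta>0$ and $f_\delta(x,s)=f(x,s+\delta)$. By compactness of $\IT^r$, this function is bounded away from $0$ for $\re s\ge0$. So $f_\delta^\#/f_\delta$ is bounded and holomorphic there, and it has modulus $1$ on the imaginary axis. We apply the Phragm\'en--Lindel\"of Principle and let $\delta\to0$ to get (\ref{eq:reflect}).

Letting $s\to+\infty$ in (\ref{eq:reflect}) gives $|F_1|\le2$ on $\IT^r$. By Lemma~\ref{lem:visser} we have $F_1=a_\lambda X^\lambda+a_\mu X^\mu$ with $a_\lambda,a_\mu\in\{\pm1\}$. Let $I$ be the segment $[\lambda,\mu]$ and let $Y=a_\lambda a_\mu X^{\mu-\lambda}$. It remains to show that $F_\ell=0$ for $0<\ell<1$.

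\textbf{Step 1.} We form the Schur--Cohn transform $g=f-\frac12F_1f^\#$. Then $g(x,s)=G(e^{-(1+s)\omega}x)$ for the real Laurent polynomial
\[
G=F-F_1\sum_\ell4^{-\ell}\,\overline{F_\ell},
\quad\text{whose part of level $\ell$ is}\quad
G_\ell=F_\ell-4^{\ell-1}F_1\overline{F_{1-\ell}}.
\]
On $\IT^r$ we have $G_0=1-|F_1|^2/4=|1-Y|^2/4$. By (\ref{eq:reflect}),
\begin{equation}\label{eq:gbound}
(1-|F_1|/2)|f|\le|g|\le2|f|\quad\text{for }\re s\ge0.
\end{equation}
So $\log|g(x,s)|$ is harmonic for $\re s>0$ whenever $Y(x)\ne1$. Its integral over $x$ is therefore harmonic too. This integral equals $N_G((1+\re s)\omega)$, so it is an affine function of $\re s$. By (\ref{eq:gbound}) and dominated convergence it tends to $\int\log G_0\,dx=-\log4$ as $\re s\to\infty$. Thus it is constant, and $N_G(\omega)=-\log4$ by continuity. By (\ref{eq:vertex}), the coefficient of $G$ at a vertex of level $\ell$ of its Newton polytope has modulus at most $2^\ell/4$.

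\textbf{Step 2.} We show that $\Delta$ is a triangle. The Newton polytope of $F-G$ is $\Delta'=I-\Delta$. Consider a vertex of the convex hull of $\Delta\cup\Delta'$ that lies in only one of $\Delta$ and $\Delta'$, and let $\ell\in[0,1]$ be its level. It is a vertex of the Newton polytope of $G$. The coefficient of $G$ there has modulus at least $1$ if the vertex lies in $\Delta$, and at least $4^{\ell-1}$ if it lies in $\Delta'$. Step 1 rules out the first case and gives $\ell=0$ in the second. The face of $\Delta'$ of level $0$ is $I-I$. Hence $\Delta'$ is the convex hull of $\Delta\cup(I-I)$.

Suppose some point of $\Delta$ lies outside the cone generated by $I$. Then there is a linear form $\varphi$ that is negative at this point, is positive on $I$, and satisfies $t=|\varphi(\lambda)-\varphi(\mu)|>0$. Both numbers $h_\pm=\max_\Delta(\pm\varphi)$ are positive. We compute the length of $\varphi(\Delta')$ from the two descriptions of $\Delta'$ and get
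\[
h_++h_-+t=\max\{h_+,t\}+\max\{h_-,t\}.
\]
This is possible only if $h_++h_-=t$. Then $\varphi(\Delta)=\varphi(I)$, which contradicts the choice of $\varphi$. So $r=2$ and $\Delta$ is the triangle with vertices $0,\lambda,\mu$.

\textbf{Step 3.} All levels of lattice points are now rational, with a common denominator $m$. If $Y(x)\neq1$, then $g(x,s)$ is a polynomial in $2^{-s/m}$ of degree at most $m$. It has constant term $G_0(x)\neq 0$ and no zeros in the open unit disk. Hence
\[
2^{-\ell}|G_\ell(x)|\le2^mG_0(x)=2^{m-2}|1-Y(x)|^2.
\]
Now $G_\ell$ is a monomial times a polynomial in the primitive monomial parallel to $I$. The inequality shows that $(1-Y)^2$ divides $G_\ell$. So $G_\ell$ is either zero or has a Newton segment at least twice as long as $I$.

Let $0<\ell<1$. The support of $G_\ell$ lies in $I-(1-\ell)I$, which is only $2-\ell$ times as long as $I$. Thus $G_\ell=0$, and $F_1$ divides $F_\ell$. But $F_\ell$ is supported on $\ell I$, which is shorter than $I$. Therefore $F_\ell=0$.
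\end{proof}

\section{Proof of Main Results}\label{sec:proofs}

For $k\in\IZ^r$ we write $z^k=(z^{k_1},\ldots,z^{k_r})$ and $|k|=\max_j|k_j|$. We call a sequence $(k_i)_{i\ge1}$ in $\IZ^r$ \textit{generic} if every non-zero $\lambda\in\IZ^r$ satisfies $\ip\lambda{k_i}\ne0$ for all large $i$. In this case the substitution $X=z^{k_i}$ keeps the terms of a given Laurent polynomial distinct for all large $i$.

We require the following three results. The first one was conjectured by Schinzel and proved by Bombieri and Zannier. We quote it from their paper with Masser.

\begin{thm}[{\cite[Theorem 1.6]{BMZ}}]\label{thm:bmz}
Let $r\ge2$ and let $F,G\in\IQ[X_1^{\pm1},\ldots,X_r^{\pm1}]$ be coprime. There is a finite set $\Lambda\subset\IZ^r\ssm\{0\}$ with the following property. If $k\in\IZ^r$ and $F(\xi^k)=G(\xi^k)=0$ for some $\xi\in\IC^\times$ that is not a root of unity, then $\ip\lambda k=0$ for some $\lambda\in\Lambda$.
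\end{thm}

\begin{thm}[{Lawton~\cite[Theorem 1]{Lawton}}]\label{thm:lawton}
For $m\ge2$ there is a constant $c_m$ with the following property. If $A\in\IC[z]$ is monic with $m$ terms and $y>0$, then $\{z\in\IT:|A(z)|\le y\}$ has measure at most $c_my^{1/(m-1)}$.
\end{thm}

\begin{thm}[{Ljunggren~\cite{Ljunggren}}]\label{thm:ljunggren}
Let $n>m\ge1$. After all cyclotomic factors are removed, $X^n\pm X^m\pm1$ is constant or irreducible over $\IQ$.
\end{thm}

\begin{lemma}\label{lem:gcd}
Let $r\ge2$ and let $(k_i)$ be generic in $\IZ^r$. Suppose $F\in\IZ[X_1^{\pm1},\ldots,X_r^{\pm1}]$ is coprime to $\overline F$ and has a Newton polytope of dimension $r$. Let $C_i\in\IZ[z]$ satisfy $C_i(0)\ne0$ and divide both $F(z^{k_i})$ and $\overline F(z^{k_i})$ in $\IQ[z^{\pm1}]$. Then all roots of $C_i$ are roots of unity for large $i$, and $\deg C_i=o(|k_i|)$.
\end{lemma}
\begin{proof}
The first claim follows from Theorem~\ref{thm:bmz}. Genericity implies $|k_i|\to\infty$. To prove the second claim we may pass to a subsequence on which $k_i/|k_i|$ converges to some $\kappa$. Let $0<\epsilon<1$. By Dirichlet's Theorem there are an integer $Q\ge1$ and $q\in\IZ^r$ with $|Q\kappa-q|\le\epsilon$. Then $0<|q|\le2Q$. Constants in $O(\cdot)$ below depend only on $F$.

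Let $W$ be a new variable and write $W^qX=(W^{q_1}X_1,\ldots,W^{q_r}X_r)$. We multiply $F(W^qX)$ and $\overline F(W^qX)$ by powers of $W$ to obtain polynomials in $W$ that are not divisible by $W$. They are coprime and have positive degree $O(Q)$ in $W$. Their resultant $R(X)$ is non-zero, lies in the ideal they generate, and has exponents of size $O(Q)$. Setting $W=1$ and $X=z^{k_i}$ shows that $C_i$ divides $R(z^{k_i})$, which is non-zero for large $i$.

Replacing $X$ by $U^qX$ has the same effect on both polynomials as replacing $W$ by $UW$, up to powers of $U$. So $R(U^qX)$ is a power of $U$ times $R(X)$. Write $k_i=\lfloor|k_i|/Q\rfloor q+l_i$, so that $|l_i|\le(\epsilon/Q+o(1))|k_i|$. Then $R(z^{k_i})$ is a power of $z$ times $R(z^{l_i})$. Therefore $\deg C_i=O(Q|l_i|)=O(\epsilon|k_i|)$ for large $i$. The lemma follows as $\epsilon$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:limit}
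Let $(k_i)$ be generic. Let $F$ be a non-constant Laurent polynomial with constant term $1$, and suppose $\ip\lambda{k_i}>0$ for all non-zero $\lambda\in\supp F$. Let $t_i>0$ satisfy $t_ik_i\to\omega\in\IR^r$. If $F(z^{k_i})$ has no zeros with $|z|<e^{-t_i}$ for all $i$, then $N_F(\omega)\le0$.
\end{lemma}
\begin{proof}
Let $A_i(z)=F(e^{-t_ik_i}z^{k_i})$. Jensen's Formula gives $\int_\IT\log|A_i|=0$. For large $i$, the polynomial $A_i$ has $m=\#\supp F$ terms and their coefficients are bounded away from $0$. Let $\delta>0$. By Theorem~\ref{thm:lawton},
\[
\int_\IT\log\max\{|A_i|,\delta\}=\int_0^\delta\operatorname{meas}\{z\in\IT:|A_i(z)|\le y\}\frac{dy}y\le c\,\delta^{1/(m-1)}
\]
with $c$ independent of $i$ and $\delta$. By genericity and Weyl's Criterion, the image of the Haar measure under $z\mapsto z^{k_i}$ converges weakly to the Haar measure of $\IT^r$. So the left-hand side tends to $\int_{\IT^r}\log\max\{|F(e^{-\omega}x)|,\delta\}\,dx\ge N_F(\omega)$. Now let $\delta\to0$.
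\end{proof}

\begin{lemma}\label{lem:trinomial}
Let $A=X^n+aX^m+b$ with $n>m\ge1$ and $a,b\in\{\pm1\}$. Set $\delta=m/n$.
\begin{enumerate}
\item[(i)] If $\delta$ is sufficiently small, then $A$ has a root $z$ with
\[
n\log|z|=\bigl(1+\delta/2+O(\delta^2)\bigr)\log2.
\]
The implied constant is absolute.
\item[(ii)] Suppose $\gcd(n,m)=1$ and that $A$ vanishes at a root of unity. After replacing $A$ by $\pm A(-X)$ if necessary, we have $a=b=1$, $3\mid n+m$, and $3\nmid m$. Moreover, the product of the cyclotomic factors of $A$ is then $X^2+X+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $z_0$ with $z_0^n=-b$ whose argument is within $\pi/n$ of that of a solution of $abz^m=1$. Then $abz_0^m=e^{i\theta}$ with $|\theta|\le\pi\delta$. The number $z_0e^{s/n}$ is a root of $A$ if $e^s=1+e^{i\theta+\delta s}$. By the Implicit Function Theorem this equation has a solution
\[
s=\log2+\tfrac12(i\theta+\delta\log2)+O(\theta^2+\delta^2).
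\]
We take real parts and obtain (i).

Let $\zeta$ be a root of unity with $A(\zeta)=0$. Then $b\zeta^n+ab\zeta^m+1=0$, so $b\zeta^n$ and $ab\zeta^m$ are the two primitive cube roots of unity. As $\gcd(n,m)=1$, the order of $\zeta$ is $3$ or $6$. After changing the sign of $X$ we may assume that it is $3$. This gives the conditions on $a,b,n,$ and $m$. The root $\zeta$ is simple as $n\ne m$. Finally, $-\zeta$ is not a root since $n$ and $m$ are not both even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We write the numerator of $T_d$ as $X^{d+2}+X^m+1$ with $m\in\{1,2\}$. By Lemma~\ref{lem:trinomial}(ii) and Theorem~\ref{thm:ljunggren}, $T_d$ is irreducible. Its roots are primitive since $T_d=X^d-X^{d-1}+\cdots$. They are non-reciprocal since $d+2\ne2m$. A root $\alpha$ with $|\alpha|>1$ satisfies $|\alpha|^d\le|\alpha|^{m-2}+|\alpha|^{-2}<2$. Together with Lemma~\ref{lem:trinomial}(i) this proves part (i).

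Suppose that part (ii) fails. Then there is a sequence of pairwise distinct minimal polynomials $P_i$, of degree $d_i$, of primitive non-reciprocal numbers with $H<2$, none of which has the form $\pm T_d(\pm X)$. We have $P_i(0)=\pm1$ as $0<|P_i(0)|<2$. We will pass to subsequences without further notice.

\textbf{Step 1.} We lift the $P_i$ to one Laurent polynomial. By Corollary~\ref{cor:short} we have $P_i/P_i^*=b_i/a_i$, where $a_i$ and $b_i$ have bounded length. So there are $r\ge1$, fixed $A,B\in\IZ[X_1^{\pm1},\ldots,X_r^{\pm1}]$, and $k_i\in\IZ^r$ with
\begin{equation}\label{eq:lift}
\frac{P_i(z)}{P_i^*(z)}=\frac{B(z^{k_i})}{A(z^{k_i})}.
\end{equation}
We take $r$ minimal among all such representations of all subsequences. Then $(k_i)$ is generic, for otherwise infinitely many $k_i$ would lie in a subgroup of rank $r-1$. We may cancel common factors and assume that $A$ and $B$ are coprime.

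The left-hand side of (\ref{eq:lift}) is inverted by $z\mapsto1/z$. By genericity, $A\overline A=B\overline B$. Coprimality then shows that $B$ is a unit times $\overline A$. In particular, $A$ and $\overline A$ are coprime. As $P_i$ and $P_i^*$ are coprime, (\ref{eq:lift}) implies that $P_i^*$ divides $A(z^{k_i})$ and that the quotient divides $\overline A(z^{k_i})$.

We multiply $A$ by a monomial to get $F$ such that $0\in\supp F$ and $\ip\lambda{k_i}>0$ for all other $\lambda\in\supp F$. Then $0$ is a vertex of the Newton polytope. Next we replace $\IZ^r$ by the subgroup generated by $\supp F$ and rename its rank $r$. This preserves genericity and the coprimality of $F$ and $\overline F$. We have
\begin{equation}\label{eq:special}
F(z^{k_i})=P_i^*C_i,
\end{equation}
where $C_i\in\IZ[z]$ divides $\overline F(z^{k_i})$ and $C_i(0)\ne0$.

If $r=1$, then $F(z^{k_i})$ and $\overline F(z^{k_i})$ have no common root in $\IC^\times$, so $C_i$ is constant. Primitivity gives $k_i=\pm1$, which is impossible as the $P_i$ are distinct. Hence $r\ge2$.

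\textbf{Step 2.} We verify the hypotheses of Proposition~\ref{prop:zerofree}. The coefficients of $F$ have no common divisor, since $F$ is coprime to $\overline F$. By Lemma~\ref{lem:gcd} we may thus assume that $\pm C_i$ is a product of cyclotomic polynomials. So the constant term and the leading coefficient of (\ref{eq:special}) are $\pm1$. We choose the sign of $F$ so that its constant term is $1$.

Let $F'$ be an irreducible factor of $F$. Suppose that $P_i^*$ does not divide $F'(z^{k_i})$ for infinitely many $i$. For these $i$, $F'(z^{k_i})$ is a unit times a product of cyclotomic polynomials. Thus
\[
F'(z^{k_i})=\pm z^{\ip{\lambda+\mu}{k_i}}\,\overline{F'}(z^{k_i})\quad\text{for some }\lambda,\mu\in\supp F'.
\]
By genericity $F'$ is a unit times $\overline{F'}$. This contradicts the coprimality of $F$ and $\overline F$. So $P_i^*$ divides $F'(z^{k_i})$ for all large $i$. But $(P_i^*)^2$ does not divide (\ref{eq:special}). Therefore $F$ is irreducible.

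Let $n_i=d_i+\deg C_i$ be the degree of (\ref{eq:special}). We have $0\le\ip\lambda{k_i}\le n_i$ on $\supp F$, and this set spans $\IR^r$. So $|k_i|=O(n_i)$, and Lemma~\ref{lem:gcd} gives $n_i/d_i\to1$. Set $t_i=(\log2)/d_i$. We may assume that $t_ik_i$ converges to some $\omega$, and then $0\le\ip\omega\lambda\le\log2$ on $\supp F$. The bound $H<2$ shows that (\ref{eq:special}) has no zeros with $|z|<e^{-t_i}$. Hence $N_F(\omega)\le0$ by Lemma~\ref{lem:limit}.

\textbf{Step 3.} We apply Proposition~\ref{prop:zerofree}. In case (A) the leading coefficient of (\ref{eq:special}) would be $\pm2$ for large $i$. So we are in case (B). We reverse (\ref{eq:special}) and drop the index $i$. Then $P$ is obtained from a trinomial $X^n\pm X^m\pm1$ by removing its cyclotomic factors, and $\delta=m/n$ tends to $0$ along the sequence. The set of roots of $P$ is stable under multiplication by the roots of unity of order dividing $\gcd(n,m)$. So $\gcd(n,m)=1$ by primitivity. For small $\delta$, the root found in Lemma~\ref{lem:trinomial}(i) is a root of $P$. As $H<2$ we get
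\begin{equation}\label{eq:final}
\frac dn\Bigl(1+\frac\delta2+O(\delta^2)\Bigr)<1.
\end{equation}

This rules out $d=n$. By Lemma~\ref{lem:trinomial}(ii), and after changing the sign of $X$ if necessary, we have
\[
P=\frac{X^n+X^m+1}{X^2+X+1},\qquad d=n-2,\qquad3\mid n+m,\qquad3\nmid m.
\]
If $m\ge5$, then $d/n\ge1-2\delta/5$, which contradicts (\ref{eq:final}) for small $\delta$. If $m=4$, then $n$ is odd and $P(-y)=0$, where $y>1$ solves $y^n=y^4+1$. But then $y^d=y^2+y^{-2}>2$. If $m=2$, then $n$ is odd and $d\equiv5\pmod6$. If $m=1$, then $3\mid d$. In the last two cases $P=T_d$, contrary to the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prime}]
Let $p\ge5$ exceed the degrees of all exceptions in Theorem~\ref{thm:main}(ii). Let $\alpha$ be an algebraic integer of degree $p$. It is non-reciprocal as $p$ is odd. If it is not primitive, then $\alpha^p$ is a rational integer of modulus at least $2$, and $H(\alpha)\ge2$. So Theorem~\ref{thm:main} shows that $H(\alpha)<2$ if and only if $p\equiv5\pmod6$ and $\alpha$ is a root of $T_p(\pm X)$.

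Part (ii) follows, since $(X^2-X+1)T_p(-X)=-(X^{p+2}-X^2-1)$ and the positive root of this trinomial has maximal modulus.

If $p\equiv1\pmod6$, we conclude that $\mh(p)=2^{1/p}$. Let $\alpha$ be extremal. Some conjugate satisfies $(\alpha_i\overline{\alpha_i})^p=4$, so $\alpha$ is not a unit. Its norm has modulus at least $2$, and hence all conjugates have modulus $2^{1/p}$. One of them is real, so $\alpha^p=\pm2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
By Theorem~\ref{thm:main} there is no limit point below $2$. Let $t>2$, and let $\delta\in(0,1)$ satisfy $t=t^\delta+1$. Let $n$ run through the large primes and set $m=\lfloor\delta n\rfloor$. The positive root $\alpha$ of $X^n-X^m-1$ has maximal modulus among the roots, and $\alpha^n\to t$. By Lemma~\ref{lem:trinomial}(ii) and Theorem~\ref{thm:ljunggren}, the degree of $\alpha$ is $n$ or $n-2$. This is odd, so $\alpha$ is non-reciprocal, and $H(\alpha)\to t$. Thus the values of $H$ are dense in $[2,\infty)$.
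\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:several}]
Suppose $F$ has no such zero. By compactness there is $t$ with $0<t<(\log2)/d$ such that $F$ has no zero in the closed polydisk of radius $e^{-t}$. Let $\omega=(t,\ldots,t)$. The mean value property gives $N_F(\omega)=0$. We replace $\IZ^r$ by the subgroup generated by $\supp F$, which has rank at least $2$. This changes neither $N_F(\omega)$ nor the irreducibility of $F$. So Proposition~\ref{prop:zerofree} applies. Both of its conclusions are impossible, as $\ip\omega\lambda\le td<\log2$ on $\supp F$.
\end{proof}

\end{document}
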